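\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem*{oldthm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bfr}{\mathbf r}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\lcm}{lcm}

\title[Averages along a given set of radii]{On spherical maximal functions and the ergodic Waring--Goldbach problem along a given set of radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every set of radii an explicit exponent, determined by its growth, its Minkowski dimension and the number of residue classes it occupies. For $n\ge6$ we prove that this is the critical exponent of the spherical maximal function along the set, for integer points and prime points alike, whenever the set has polylogarithmic growth, and for arbitrary sets whenever the exponent lies outside $[\frac n{n-1},\frac{n-3}{n-4})$. Sharp pointwise ergodic theorems follow.
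\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper lies between harmonic analysis, number theory and ergodic theory. We ask how the behavior of averages over the integer points, or the prime points, of a sphere depends on which radii are allowed.

For $f:\Z^n\to\mathbb C$, let
\[
B_\la f(x)=\frac1{\#\{y\in\Z^n:|y|^2=\la\}}\sum_{|y|^2=\la}f(x-y),\qquad
A_\la f(x)=\frac1{R(\la)}\sum_{|\mathbf p|^2=\la}(\log\mathbf p)f(x-\mathbf p).
\]
Here $\mathbf p$ runs over vectors of primes, $\log\mathbf p=\prod_i\log p_i$, and $R(\la)$ is chosen so that $A_\la1=1$. We consider $A_\la$ for $\la$ in the set $\Gamma$ of integers $\la\equiv n\pmod{24}$ with $R(\la)>0$. When $n\ge5$, Hua's theorem \cite{Hua} shows that $\Gamma$ contains all large integers in this class and that $R(\la)\asymp\la^{n/2-1}$ on $\Gamma$. For an infinite set $\La\subset\N$, write
\[
B_\La f=\sup_{\la\in\La}|B_\la f|,\qquad A_\La f=\sup_{\la\in\La}|A_\la f|\quad(\La\subset\Gamma).
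\]

Magyar, Stein and Wainger \cite{MSW} proved that for $n\ge5$ the operator $B_\N$ is bounded on $\ell^p(\Z^n)$ exactly when $p>n/(n-2)$. Anderson, Cook, Hughes and Kumchev \cite{ACHK} obtained the same range for $A_\Gamma$ when $n\ge7$, along with a pointwise ergodic theorem. The exponent $n/(n-2)$ comes from a point mass, which detects that almost every radius is present. Thinner sets should do better, and in Euclidean space one knows exactly how much better. Let $\nu_\infty(X,h)\ge1$ be the least number of intervals of length $X/h$ that cover $\La\cap[X,2X]$, and put
\[
\beta(\La)=\limsup_{h\to\infty}\ \sup_{X\ge1}\frac{\log\nu_\infty(X,h)}{\log h}.
\]

\begin{oldthm}[Seeger--Wainger--Wright \cite{SWW}]
The maximal function of the spherical means on $\R^n$ with radii $\sqrt\la$, $\la\in\La$, is bounded on $L^p(\R^n)$ when $p>1+\beta(\La)/(n-1)$, and is unbounded for smaller $p$.
\end{oldthm}

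The discrete counterpart has been open since \cite{MSW}, even for lacunary sets. The first progress was made by Hughes \cite{H19}. Kesler, Lacey and Mena \cite{KLM} showed that $B_\La$ is bounded for $p>(n-2)/(n-3)$ if $\La$ is lacunary. Cook \cite{Cook} found a sequence of factorials for which every $p>1$ is admissible, and \cite{KLM} enlarged this class. On the other hand, a construction of Zienkiewicz, extended by Cook and Hughes \cite{CH}, gives arbitrarily thin sets for which $B_\La$ is unbounded near $\ell^1$. Recently Lee, Li, Liang and Shen \cite{LLLS} found the critical exponents of certain sets built from factorials. Hughes \cite{H26} asked for the critical exponent of a general set. He conjectured that it is the larger of $1+2\delta(\La)/(n-2)$, where
\[
\delta(\La)=\limsup_{X\to\infty}\frac{\log\#(\La\cap[1,X])}{\log X},
\]
and the supremum over primes $\varpi$ of $1+\dim_\varpi(\La)/(n-1)$, where $\dim_\varpi$ is the $\varpi$-adic upper Minkowski dimension.

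It turns out that the primes cannot be examined one at a time. Let $\nu(q)$ be the number of residue classes modulo $q$ that meet $\La$, and let $\omega(q)$ be the number of distinct prime factors of $q$. We define
\begin{equation}\label{P}
\alpha(\La)=\limsup_{q\to\infty}\frac{\log\nu(q)}{\log\big(q^{n-1}/\omega(q)!\big)},\qquad
P(\La)=1+\max\Big\{\alpha(\La),\ \frac{\beta(\La)}{n-1},\ \frac{2\delta(\La)}{n-2}\Big\}.
\end{equation}
Since $\omega(q)!\le q$, we always have $\alpha(\La)\le1/(n-2)$ and $P(\La)\le n/(n-2)$. We call $\La$ \emph{sparse} if $\#(\La\cap[1,X])\lesssim(\log X)^C$ for some $C$ and all $X\ge2$. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge6$, and let $\La\subset\N$ be infinite. The operator $B_\La$ is unbounded on $\ell^p(\Z^n)$ when $1\le p<P(\La)$. It is bounded when $p>P(\La)$, provided that at least one of the following holds:
\begin{itemize}
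\item[(i)] $\La$ is sparse;
\item[(ii)] $P(\La)<n/(n-1)$;
\item[(iii)] $p>(n-3)/(n-4)$.
\end{itemize}
If $\La\subset\Gamma$, the same statements hold for $A_\La$.
\end{thm}

In particular, every lacunary set has critical exponent exactly $1+\alpha(\La)$. Parts (ii) and (iii) give two further corollaries, in which nothing is assumed about the structure of $\La$. Both hold for $A_\La$ as well when $\La\subset\Gamma$.

\begin{cor}\label{cor1}
Let $n\ge6$. Then $B_\La$ is bounded on $\ell^p(\Z^n)$ for every $p>1$ if and only if $\beta(\La)=0$ and $\nu(q)\lesssim_\eps q^\eps$ for every $\eps>0$.
\end{cor}

\begin{cor}\label{cor2}
Let $n\ge6$ and $\delta(\La)\ge(n-2)/(2n-8)$. Then the critical exponent of $B_\La$ is $1+2\delta(\La)/(n-2)$.
\end{cor}

\begin{remark}
Corollary \ref{cor2} proves Hughes's conjecture for sets of fast enough polynomial growth. For sparse sets, \eqref{P} is the form that the conjecture has to take. For example, $\La=\{j!\}$ has $\delta(\La)=0$ and all $\varpi$-adic dimensions zero. But every unit modulo $\varpi$ is a quotient of two factorials, so $\nu(\varpi)^2\ge\varpi-1$ and $\alpha(\La)\ge1/(2n-2)$.
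\end{remark}

\begin{remark}
Theorem \ref{main} falls short of a complete answer for sets that are not sparse and satisfy $n/(n-1)\le P(\La)<(n-3)/(n-4)$. For these it shows only that the critical exponent lies between $P(\La)$ and $(n-3)/(n-4)$, an uncertainty of at most $3/((n-1)(n-4))$. The set of squares is an example. We expect the exponent to be $P(\La)$ here too. We do not treat the endpoint $p=P(\La)$, the dimension $n=5$, or forms of higher degree.
\end{remark}

The upper bounds for prime points come from a comparison principle. It is a version of \cite[Theorem 6]{ACHK} that holds along every set of radii and needs no hypothesis on a main term.

\begin{thm}\label{comparison}
Let $n\ge6$, $\La\subset\Gamma$ and $1<p\le2$. If $B_\La$ is bounded on $\ell^p(\Z^n)$, then $A_\La$ is bounded on $\ell^{p_1}(\Z^n)$ for every $p_1>p$.
\end{thm}

Next, let $T=(T_1,\dots,T_n)$ be commuting invertible measure preserving transformations of a standard probability space $(\Omega,\mu)$. We call $T$ \emph{fully ergodic} if, for each $s\ge1$, only constants are invariant under all of $T_1^s,\dots,T_n^s$. Put
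\[
\mathcal A_\la f(x)=\frac1{R(\la)}\sum_{|\mathbf p|^2=\la}(\log\mathbf p)f(T_1^{p_1}\cdots T_n^{p_n}x).
\]

\begin{thm}\label{ergodic}
Let $n\ge7$, let $\La\subset\Gamma$ be infinite, and let $T$ be fully ergodic. If $p>P(\La)$ and one of {\rm(i)--(iii)} holds, then for every $f\in L^p(\Omega)$ we have $\mathcal A_\la f\to\int f\,d\mu$ almost everywhere as $\la\to\infty$ in $\La$. If $1\le p<P(\La)$ and the action is free, then for some $f\in L^p(\Omega)$ these averages are unbounded on a set of positive measure.
\end{thm}

We now say where the factorial in \eqref{P} comes from, and what the proof involves. Take $j$ coprime moduli of size about $Q$, and suppose that $\La$ offers $K$ independent choices of a residue for each of them. A well chosen sphere can then pass through a random sparse set modulo a positive proportion of these moduli at once. This destroys the maximal inequality unless $K\lesssim(Q^{n-1}/j)^{p-1}$, and the product of the $j$ factors $1/j$ is the factorial.

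For the upper bound, the difficulty is that the usual triangle inequality over the denominators in the circle method loses a power of $Q$. We avoid it in three ways. For very large radii, we add the primes one at a time in random order, which reduces matters to moduli that are pairwise coprime. For intermediate radii, we use high moments, in the spirit of Kim and Vu \cite{KV}. For small radii in a dense set, we count pairs of points on a common sphere.

Section \ref{sec2} contains the estimates for averages modulo $q$. In Section \ref{sec3} we approximate $B_\la$ by a main term, which is estimated in Section \ref{sec4}. Section \ref{sec5} completes the upper bounds for integer points, and Section \ref{sec6} proves Theorem \ref{comparison}. The lower bounds are in Section \ref{sec7}, and the corollaries and the ergodic theorem are in Section \ref{sec8}.

\section{Bounds for local averages}\label{sec2}

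Throughout, $n\ge6$, $1<p\le2$, $p'$ is the conjugate exponent, and
\[
\gamma=p-1=p/p'.
\]
We write $\alpha,\beta,\delta$ for the exponents of $\La$. Implied constants may depend on $n$, $p$, $\La$ and on an arbitrarily small $\eps>0$. The letter $\varpi$ denotes a prime, $e(z)=e^{2\pi iz}$, $\Z_q=\Z/q\Z$, $\U_q=\Z_q^*$, and $c_q$ is Ramanujan's sum. We use the divisor bound freely, as well as the following consequence of Rankin's trick: for fixed $C$ and $M\le W^C$,
\begin{equation}\label{rankin}
\#\{d\le W:\ \varpi\mid d\Rightarrow\varpi\mid M\}\lesssim W^\eps.
\end{equation}

We identify $q$-periodic functions with functions on $\Z_q^n$. Norms, convolutions and the mean $\E$ of such functions refer to the uniform probability measure. For $a\in\U_q$, let $G_{a/q}$ be convolution with $e(a|y|^2/q)$. The evaluation of Gauss sums gives $\|G_{a/q}\|_{2\to2}\lesssim q^{-n/2}$. It is classical that, uniformly in $\la$ and $q$,
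\begin{equation}\label{count}
\#\Sigma_{\la,q}\asymp q^{n-1},\qquad \Sigma_{\la,q}=\{y\in\Z_q^n:|y|^2\equiv\la \bmod q\}.
\end{equation}
Let $D_{\la,q}$ and $C_{\la,q}$ be the convolution operators with kernels
\[
c_q(|y|^2-\la)\qquad\text{and}\qquad q\one_{\Sigma_{\la,q}}(y)=\sum_{d\mid q}c_d(|y|^2-\la).
\]
Both factor over coprime moduli. If $(q,r)=1$ and $f$ has period $qr$, then an operator with modulus $q$ acts on $x\bmod q$ and leaves $x\bmod r$ fixed, and $\E_q$ is the mean over $x\bmod q$. We have $D_{\la,q}=\sum_{a\in\U_q}e(-a\la/q)G_{a/q}$ and $|c_q|\le q$. Interpolation between $p=2$ and $p=1$ therefore gives
\begin{equation}\label{allres}
\Big\|\sup_\la|D_{\la,q}f|\Big\|_p\lesssim q^{1-n/p'}\|f\|_p .
\end{equation}

We also need the sharp bound for a single $\la$. Interpolation does not give it when $\la$ and $q$ have a large common factor, because $\Sigma_{\la,q}$ then resembles a cone. We use a density decomposition of the kind introduced by Heo, Nazarov and Seeger \cite{HNS}.

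\begin{lemma}\label{single}
If $p'\ge4$, then $\|D_{\la,q}\|_{p\to p}\lesssim q^{\eps-(n-1)/p'}$, uniformly in $\la$.
\end{lemma}

\begin{proof}
By multiplicativity, it suffices to treat $q=\varpi^m$ with a power of $\log q$ in place of $q^\eps$. At the cost of another logarithm, it suffices to test $D=D_{\la,q}$ on the indicator of a set $E\subset\Z_q^n$. Let $\mu$ be the measure of $E$. For $u=1,2,4,\dots$, let $E_u$ be the set of $y\in E$ with
\[
u\le\max_{d\mid q}\ \frac dq\,\#\{z\in E:z\equiv y\bmod d\}<2u.
\]
There are $O(\log q)$ such sets, and they partition $E$.

Expand $D^*D$ into the operators $G_{b/q}^*G_{a/q}$. Each has $L^2$ norm $O(q^{-n})$, and its kernel is $h\mapsto\E_y\,e((a|y+h|^2-b|y|^2)/q)$. If $(a-b,q)=d$ and $R=q/d$, this kernel is $O(R^{-n/2})$ and vanishes unless $d\mid2h$. At most $qR$ pairs $(a,b)$ belong to a given $d$, and each class modulo $d$ contains at most $2uR$ points of $E_u$. Hence
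\begin{equation}\label{L2u}
\|D\one_{E_u}\|_2^2\lesssim q^{1-n}\mu\sum_{R\mid q}\min\big(R,\,uR^{2-n/2}\big)\lesssim(\log q)\,q^{1-n}\mu\,u^{1/2},
\end{equation}
because $n\ge6$. By \eqref{count} we also have $\|D\one_{E_1}\|_1\lesssim\mu$. These two bounds give
\begin{equation}\label{Lpu}
\|D\one_{E_u}\|_p\lesssim(\log q)\,q^{-(n-1)/p'}\mu^{1/p}
\end{equation}
for $u=1$.

If $u\ge2$, each point of $E_u$ lies in a class $B=y_B+d_B\Z^n$ with $d_B\mid q/\varpi$ and $\#(E\cap B)\ge uq/d_B$. The maximal such classes are disjoint, so $\sum_B1/d_B\le\mu q^{n-1}/u$. The kernel of $D$ vanishes unless $|y|^2\equiv\la\bmod q/\varpi$. Thus $D\one_{E_u}$ is supported in the union of the sets $\{x:|x-y_B|^2\equiv\la\bmod d_B\}$, which has measure $O(\mu q^{n-1}/u)$. H\"older's inequality on this union, together with \eqref{L2u}, gives \eqref{Lpu} with the additional factor $u^{1/p'-1/4}\le1$. It remains to sum over $u$.
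\end{proof}

Suppose that $\gamma>\alpha$. Since $q^{n-1}/\omega(q)!\ge q^{n-2}$, there is an $\eta\in(0,1)$ such that
\begin{equation}\label{hyp}
\nu(q)\lesssim q^{-3\eta}\big(q^{n-1}/\omega(q)!\big)^\gamma .
\end{equation}
For a periodic function $f$, let $f_q$ denote its average over residue classes modulo $q$.

\begin{lemma}\label{level1}
Let $p'\ge4$ and $\gamma>\alpha$. If $Q\ge2$ and $\mathcal S$ is a set of pairwise coprime integers in $[Q,2Q)$, then
\[
\Big\|\sup_{\la\in\La}\sum_{q\in\mathcal S}|D_{\la,q}f_q|\Big\|_p\lesssim Q^{-\eta}\|f\|_p .
\]
\end{lemma}

\begin{proof}
Functions $h_q$ of period $q\in\mathcal S$ are independent random variables. Rosenthal's inequality \cite{Ros} therefore gives
\[
\Big\|\sum_q(h_q-\E h_q)\Big\|_{p'}\lesssim\Big(\sum_q\|h_q\|_{p'}^{p'}\Big)^{1/p'}+\Big(\sum_q\|h_q\|_2^2\Big)^{1/2}.
\]
By duality, $f_q=\E f+u_q+v_q$, where $u_q$ and $v_q$ have period $q$ and
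\[
\Big(\sum_q\|u_q\|_p^p\Big)^{1/p}+\Big(\sum_q\|v_q\|_2^2\Big)^{1/2}\lesssim\|f\|_p .
\]
By the case $p=2$ of \eqref{allres}, the terms $\E f$ and $v_q$ contribute $O(Q^{2-n/2}\|f\|_p)$, which is acceptable.

Put $Z_{q,\la}=|D_{\la,q}u_q|$. By Lemma \ref{single},
\[
\Theta:=\sum_q\max_\la\|Z_{q,\la}\|_p^p\lesssim Q^{\eta/2-(n-1)\gamma}\|f\|_p^p .
\]
By \eqref{hyp}, any product of $j$ distinct members of $\mathcal S$ has $\nu\le K^j/j!^\gamma$, where $K=CQ^{(n-1)\gamma-3\eta}$. Let $Z_j^*$ be the supremum over $\la\in\La$ of the $j$th largest of the numbers $Z_{q,\la}$, $q\in\mathcal S$. Clearly $\|Z_1^*\|_p^p\le K\Theta$. For $j\ge2$, take a union bound over $j$-element subsets of $\mathcal S$ and over the classes of $\La$ modulo their product. Independence and Chebyshev's inequality give
\[
\mathbb P(Z_j^*>z)\le\frac{K^j}{j!^\gamma}\cdot\frac{(\Theta z^{-p})^j}{j!}\le\Big(\frac{e^pK\Theta}{(jz)^p}\Big)^j .
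\]
Hence $\|Z_j^*\|_p\lesssim(K\Theta)^{1/p}/j$ for all $j$. Summing over $j\le\#\mathcal S$, we obtain the bound $(\log Q)(K\Theta)^{1/p}\lesssim Q^{-\eta}\|f\|_p$.
\end{proof}

\begin{prop}\label{profinite}
Let $p'\ge4$ and $\gamma>\alpha$. Then, uniformly in $L$,
\[
\Big\|\sup_{\la\in\La}|C_{\la,L}f|\Big\|_{L^p(\Z_L^n)}\lesssim\|f\|_{L^p(\Z_L^n)} .
\]
\end{prop}

\begin{proof}
For a set $\mathcal P$ of prime factors of $L$, let $L(\mathcal P)$ be the largest divisor of $L$ composed of these primes. Write $C_\la^{\mathcal P}=C_{\la,L(\mathcal P)}$ and $\E^{\mathcal P}=\E_{L(\mathcal P)}$, and let $\mathcal N(\mathcal P)$ be the $L^p$ norm of $\sup_{\la\in\La}|C_\la^{\mathcal P}\,\cdot\,|$. The operators are positive, so $\mathcal N(\mathcal P\cup\mathcal P')\le\mathcal N(\mathcal P)\mathcal N(\mathcal P')$ for disjoint sets. Define
\[
\mathcal L_\la^{\mathcal P}=\sum_{\varpi\in\mathcal P}\big(C_\la^{\{\varpi\}}-\E^{\{\varpi\}}\big)\E^{\mathcal P\setminus\{\varpi\}} .
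\]
On functions of period $L(\mathcal P)$, this is the sum of $D_{\la,q}f_q$ over the prime powers $q\mid L(\mathcal P)$. The prime powers in any interval $[Q,2Q)$ are pairwise coprime. So if all members of $\mathcal P$ are at least $Y$, Lemma \ref{level1} and Fubini's theorem show that $\sup_{\la\in\La}|\mathcal L_\la^{\mathcal P}\,\cdot\,|$ has norm $O(Y^{-\eta})$. In particular $\mathcal N(\{\varpi\})\lesssim1$.

Now let $\mathcal P\subset[Y,2Y)$ have $M$ elements. Let $T_{\la,m}$ be the average of $C_\la^{\mathcal B}\E^{\mathcal P\setminus\mathcal B}$ over the $m$-element subsets $\mathcal B$ of $\mathcal P$. Then $T_{\la,0}=\E^{\mathcal P}$ and $T_{\la,M}=C_\la^{\mathcal P}$. Adding a random prime to $\mathcal B$ shows that
\[
T_{\la,m+1}-T_{\la,m}=\frac1{M-m}\binom Mm^{-1}\sum_{\#\mathcal B=m}C_\la^{\mathcal B}\,\mathcal L_\la^{\mathcal P\setminus\mathcal B}.
\]
Since $C_\la^{\mathcal B}$ is positive, we may take the suprema over $\la$ in the two factors separately. Summing over $m$ gives
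\[
\mathcal N(\mathcal P)\le1+CY^{-\eta}(\log Y)\max_{\mathcal B\subset\mathcal P}\mathcal N(\mathcal B).
\]
Apply this to the subset of $[Y,2Y)$ for which $\mathcal N$ is largest. When $Y$ is large, we find that $\mathcal N(\mathcal P)\le1+Y^{-\eta/2}$ for all $\mathcal P\subset[Y,2Y)$. The product of these bounds over dyadic $Y$ converges, and only boundedly many primes remain.
\end{proof}

\section{The Approximation Formula}\label{sec3}

Let $\sigma_\la(y)=\la^{1-n/2}\one_{|y|^2=\la}$, so that $B_\la f\asymp\sigma_\la*f$ for $f\ge0$. Let $d\sigma_\la$ be the invariant measure of mass $\pi^{n/2}/\Gamma(n/2)$ on the real sphere of radius $\sqrt\la$. Fix a Schwartz function $\phi$ whose Fourier transform equals $1$ on $[-\frac18,\frac18]^n$ and is supported in $[-\frac14,\frac14]^n$, and put $\phi_s=s^{-n}\phi(\cdot/s)$. In terms of kernels, Propositions 3.1 and 4.1 of \cite{MSW} state that
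\[
\sigma_\la=\sum_{q\ge1}\sum_{a\in\U_q}e(-a\la/q)M_\la^{a/q}+\mathcal E_\la,\qquad M_\la^{a/q}(y)=e(a|y|^2/q)\,(d\sigma_\la*\phi_q)(y),
\]
where
\[
\Big\|\sup_\la|M_\la^{a/q}*f|\Big\|_2\lesssim q^{-n/2}\|f\|_2,\qquad
\Big\|\sup_{X\le\la\le2X}|\mathcal E_\la*f|\Big\|_2\lesssim X^{1-n/4}\|f\|_2 .
\]
We need a variant in which the analytic factor does not depend on $q$; compare \cite{Cook,KLM,LLLS}. Put $s=\la^{1/8}$ and $\Psi_\la=d\sigma_\la*\phi_s$.

\begin{lemma}[Approximation Formula]\label{approx}
Let $W\ge1$, and let $\mathcal Q\subset[1,X^{1/8}]$ be a set of integers that contains every $q\le W$. Put $K_\la(y)=\sum_{q\in\mathcal Q}c_q(|y|^2-\la)$. Then
\[
\Big\|\sup_{\la\ge X}\big|(\sigma_\la-K_\la\Psi_\la)*f\big|\Big\|_2\lesssim W^{-1}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
The terms $\mathcal E_\la$ contribute $O(X^{-1/2})$ to the operator norm, and the moduli $q\notin\mathcal Q$ contribute $O(W^{-1})$. For $q\in\mathcal Q$ we have $q\le s$, and $\widehat{\phi_q}-\widehat{\phi_s}$ is supported where $1/(8s)\le|\xi|_\infty\le1/(4q)$. By the Fourier decay of $d\sigma_\la$, the multiplier of $M_\la^{a/q}-e(a|y|^2/q)\Psi_\la$ is
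\[
O\big(q^{-n/2}(s/\sqrt\la)^{(n-1)/2}\big)=O\big(q^{-n/2}\la^{-15/16}\big).
\]
We sum over $a$ and $q$, and bound the supremum over $\la\ge X$ by the $\ell^2$ sum. This contributes $O(X^{-7/16})$.
\end{proof}

Next we separate the real variable from the arithmetic one. Let $\Phi(z)=(1+|z|)^{-n-1}$ and $\widetilde\Psi_\la=d\sigma_\la*\Phi_s$. Then $|\Psi_\la|+s|\nabla\Psi_\la|\lesssim\widetilde\Psi_\la$, and $\widetilde\Psi_\la$ changes by a bounded factor over distances $O(s)$. For a positive integer $H$ and a function $g$ on $\Z^n$, define
\[
S_\la g(m)=\sum_{m'\in\Z^n}H^n\widetilde\Psi_\la(H(m-m'))g(m'),\qquad S_*g=\sup_{\la\in\La,\ \la\ge H^8}S_\la|g| .
\]
Regard $g$ as a step function on cubes of side $H$ in $\R^n$. Then $S_*$ is dominated by the composition of the Hardy--Littlewood maximal function with the Euclidean spherical maximal function along $\La$. By the theorem of Seeger, Wainger and Wright,
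\begin{equation}\label{Sstar}
\|S_*g\|_p\lesssim\|g\|_p\quad\text{uniformly in $H$, if }\gamma>\beta/(n-1).
\end{equation}

We shall work with functions $F(m,x)$ on $\Z^n\times\Z^n$ that are periodic in $x$. The operators $S_\la$ act on $m$, and those of Section \ref{sec2} act on $x$. Let $I_m=Hm+[0,H)^n$, and put
\[
F^\flat(x)=F(m,x)\quad(x\in I_m),\qquad \tn F_p^p=H^n\sum_m\E_x|F(m,x)|^p .
\]
For $1\le p\le2$ we have
\begin{equation}\label{flat}
\|F^\flat\|_p^p\le2^n\tn F_p^p\quad\text{whenever $F$ has period at most $H$.}
\end{equation}
For a finite set $E\subset\Z^n$ and $q\le H$, let
\[
\rho_q[E](m,x)=(q/H)^n\,\#\{y\in E\cap I_m:y\equiv x\bmod q\}.
\]
Then $\rho_q[E]\le2^n$ and $\tn{\rho_q[E]}_1=\#E$.

Let $0<t<1$ and $W=\lceil C_0/t\rceil$, where $C_0$ is a large constant. Suppose that $\mathcal Q\subset[1,H]$ contains every $q\le W$, and that $\la\ge H^{32}$. For $x\in I_m$ and $y\in I_{m'}$, replace $\Psi_\la(x-y)$ by $\Psi_\la(H(m-m'))$. Since $|K_\la|\le H^2$, this changes $(K_\la\Psi_\la)*\one_E(x)$ by $O(H^3/s)=O(1/W)$. What remains is at most a constant times
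\[
\mathcal T_\la[E]=\Big(S_\la\Big|\sum_{q\in\mathcal Q}D_{\la,q}\,\rho_q[E]\Big|\Big)^\flat .
\]
Lemma \ref{approx} and Chebyshev's inequality now show that, for any set $\La'$ of integers $\la\ge H^{32}$,
\begin{equation}\label{reduction}
\#\{B_{\La'}\one_E>t\}\lesssim\#E+\#\Big\{\sup_{\la\in\La'}\mathcal T_\la[E]>ct\Big\},
\end{equation}
where $c>0$ depends only on $n$.

\section{Estimation of the main term}\label{sec4}

We keep the notation $t$, $W$, $E$. The purpose of this section is to prove the following bound for large radii.

\begin{prop}\label{large}
Let $\gamma>\beta/(n-1)$, $\eps>0$ and $A\ge1$. There is an integer $C_1=C_1(\eps,A)$ such that
\[
\#\{B_{\La'}\one_E>t\}\lesssim t^{-p-\eps}\,\#E
\]
for every $\La'\subset\La$ that satisfies one of the following:
\begin{itemize}
\item[(a)] $p'<n-1$ and $\min\La'\ge W^{32C_1}$;
\item[(b)] $p'\ge4$, $\gamma>\alpha$, $\min\La'\ge W^{32C_1}$ and $\#\La'\le W^A$;
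\item[(c)] $p'\ge4$, $\gamma>\alpha$ and $\min\La'\ge\lcm(1,\dots,W)^{32}$.
\end{itemize}
\end{prop}

Case (c) is immediate. Take $H=L=\lcm(1,\dots,W)$, and let $\mathcal Q$ be the set of divisors of $L$. Then $\mathcal T_\la[E]=(S_\la C_{\la,L}\,\rho_L[E])^\flat$. By \eqref{flat}, \eqref{Sstar} and Proposition \ref{profinite}, the supremum over $\La'$ has $\ell^p$ norm $O((\#E)^{1/p})$, and we apply \eqref{reduction}.

In cases (a) and (b), we take $H=W^{C_1}$ and $\mathcal Q=\{1,\dots,W\}$. It suffices to obtain losses of the form $W^{O(\eps)}$, since $\eps$ can be renamed at the end.

\begin{lemma}\label{core}
Assume {\rm(a)} or {\rm(b)}, with $C_1$ large, and let $r\le W$. For each $q\le W$ coprime to $r$, let $u_q(m,x)$ have period $qr$ in $x$, and put $Z_{q,\la}=S_\la|D_{\la,q}u_q|$. Then
\[
\Big\|\sup_{\la\in\La'}\sum_qZ_{q,\la}^\flat\Big\|_p\lesssim W^{4\eps}\Big(\sum_q\tn{u_q}_p^p\Big)^{1/p}.
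\]
\end{lemma}

\begin{proof}
In case (a), \eqref{flat}, \eqref{Sstar} and \eqref{allres} bound the left side by $\sum_qq^{1-n/p'}\tn{u_q}_p$. H\"older's inequality finishes the proof, because $\sum_qq^{p'-n}<\infty$.

We turn to case (b). For $d\le W$ coprime to $r$, define
\[
V_{d,\la}=\Big(\sum_{v}\E_v|D_{\la,d}u_{dv}|^p\Big)^{1/p},\qquad V=\max_d\ \max_{\la\in\La}\ (S_*V_{d,\la})^\flat,
\]
where $v\le W/d$ runs over the integers coprime to $dr$. The function $V_{d,\la}$ has period $dr$ and depends only on $\la\bmod d$. By \eqref{flat}, \eqref{Sstar}, Lemma \ref{single} and \eqref{hyp},
\begin{equation}\label{V}
\|V\|_p^p\lesssim\sum_d\nu(d)\,d^{\eps-(n-1)\gamma}\sum_v\tn{u_{dv}}_p^p\lesssim W^{2\eps}\sum_q\tn{u_q}_p^p .
\end{equation}
Now write $D_{\la,dv}=D_{\la,v}D_{\la,d}$ and apply Lemma \ref{single} in the variable $x\bmod v$. With H\"older's inequality in $v$, this gives the pointwise bound
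\begin{equation}\label{condmean}
\sum_v\E_vZ_{dv,\la}\lesssim S_\la\Big[\sum_vv^{-(n-2)/p'}\big(\E_v|D_{\la,d}u_{dv}|^p\big)^{1/p}\Big]\lesssim S_\la V_{d,\la}.
\end{equation}

Fix $\tau>0$, $m$ and $\la\in\La'$. Let $Y_q$ equal $Z_{q,\la}$ at those $x$ where $Z_{q,\la}>\tau/W$ and where $S_\la V_{d,\la}\le\tau$ for every $d\mid q$ with $(d,q/d)=1$. Let $Y_q=0$ elsewhere. Then $Y_q$ has period $qr$. We claim that for each fixed $k$,
\begin{equation}\label{moment}
\sum_{q_1,\dots,q_k}\E\,(Y_{q_1}\cdots Y_{q_k})\lesssim(W^\eps\tau)^{k-1}\sum_q\E\,Y_q .
\end{equation}
Indeed, fix $q_1,\dots,q_{k-1}$ and write $q_k=dv$, where $d$ is composed of primes dividing $q_1\cdots q_{k-1}$ and $v$ is coprime to that product. The factors $Y_{q_1},\dots,Y_{q_{k-1}}$ do not depend on $x\bmod v$. By \eqref{condmean} and the definition of $Y_q$, the sum of $\E_vY_{dv}$ over these $v$ is $O(\tau)$ at every point. By \eqref{rankin}, there are $O(W^\eps)$ values of $d$. So \eqref{moment} follows by induction.

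Take $k=\lceil(A+1)/\eps\rceil$ and $C_1\ge k+1$. Each product in \eqref{moment} has period at most $H$, so \eqref{flat} applies to it. At a point where $V\le\tau$, we have $\sum_qZ_{q,\la}^\flat\le\tau+\sum_qY_q$. Markov's inequality and a union bound over $\La'$ yield
\[
\#\Big\{\sup_{\la\in\La'}\sum_qZ_{q,\la}^\flat>2W^{2\eps}\tau\Big\}\lesssim\#\{V>\tau\}+\frac{W^{-\eps k}}\tau\sum_{\la\in\La'}\sum_q\tn{Z_{q,\la}\one_{Z_{q,\la}>\tau/W}}_1 .
\]
Integrate this against $\tau^{p-1}\,d\tau$. The first term on the right gives $O(\|V\|_p^p)$. The second gives at most a constant times
\[
W^{1-\eps k}\sum_{\la\in\La'}\sum_q\tn{Z_{q,\la}}_p^p\lesssim W^{1+A-\eps k}\sum_q\tn{u_q}_p^p ,
\]
by \eqref{Sstar} and Lemma \ref{single}. The lemma now follows from \eqref{V}.
\end{proof}

We cannot apply Lemma \ref{core} with $u_q=\rho_q[E]$, because the same part of $E$ would be counted for many $q$. So we first split $E$ into pieces that have no density increment inside a residue class. Similar splittings are used in \cite{KLLM} and \cite{GS}.

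\begin{proof}[Proof of Proposition \ref{large} in cases {\rm(a)} and {\rm(b)}]
We work in each cube $I_m$, starting from $E'=E\cap I_m$. As long as $\#E'>W^{-3}H^n$, choose a residue class $B$, of modulus $q_B\le H$, that maximizes $q_B^{n-\eps}\#(E'\cap B)$. Put $E_B=E'\cap B$, and remove $E_B$ from $E'$. Comparison with the class of modulus $1$ shows that $q_B\le(2^nW^3)^{1/\eps}$. We take $C_1$ so large that $q_BW\le H$. The points left over in all the cubes contribute $O(W^2\cdot W^{-3})$ to $\mathcal T_\la[E]$, which is less than $ct/2$. We discard them.

Let $M\le W$ and $g=(M,q_B)$. A class modulo $M$ that meets $B$ does so in a class of modulus $Mq_B/g\le H$. By the choice of $B$, it contains at most $(g/M)^{n-\eps}\#E_B$ points of $E_B$. This means that
\begin{equation}\label{global}
\rho_M[E_B]\le W^\eps\rho_{(M,q_B)}[E_B].
\end{equation}

For coprime $q$ and $r$, let $E^{q,r}$ be the union, over all cubes, of the pieces $E_B$ for which $(r,q_B)=1$ and every prime factor of $q$ divides $q_B$. For fixed $M$, the sets $E^{q,r}$ with $qr=M$ partition the union of the pieces. By \eqref{global}, when $qr\le W$,
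\[
\rho_{qr}[E^{q,r}]\le U_q:=W^\eps\sum_{g\mid q}\rho_g[E^{q,1}],
\]
and $U_q$ has period $q$. By \eqref{rankin}, each piece lies in $O(W^\eps)$ of the sets $E^{q,1}$ with $q\le W$. Hence $\sum_q\tn{U_q}_p^p\lesssim W^{4\eps}\#E$.

Put $u_q^{a/r}=G_{a/r}\,\rho_{qr}[E^{q,r}]$ for $a\in\U_r$ and $qr\le W$. The $L^2$ bound for $G_{a/r}$ in the variable $x\bmod r$ gives $\tn{u_q^{a/r}}_p\lesssim r^{-n/2}\tn{U_q}_p$. Expanding the factor $D_{\la,r}$ of $D_{\la,qr}$, we see that the pieces contribute at most
\[
\sum_{r\le W}\sum_{a\in\U_r}\ \sum_{\substack{q\le W/r\\(q,r)=1}}\big(S_\la|D_{\la,q}u_q^{a/r}|\big)^\flat
\]
to $\mathcal T_\la[E]$. Apply Lemma \ref{core} for each $a/r$. Since $\sum_rr^{1-n/2}<\infty$, the supremum over $\La'$ of this expression has $\ell^p$ norm $O(W^{8\eps}(\#E)^{1/p})$. Now use \eqref{reduction}.
\end{proof}

\section{The integral maximal function}\label{sec5}

For sets of polynomial growth we need a bound at a single scale. Its first case uses the divisor bound for sums of Ramanujan sums, as in \cite{KLM}. Its second case uses a moment of an incidence function, a device that also appears in \cite{HY}.

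\begin{lemma}\label{scale}
Let $1/(n-4)\le\gamma\le2/(n-2)$ and $\kappa=(n-2)\gamma$. If $\La'\subset[N^2/4,N^2]$ and $\#\La'\lesssim N^\kappa$, then
\[
\#\{B_{\La'}\one_E>t\}\lesssim N^\eps t^{-p}\,\#E .
\]
\end{lemma}

\begin{proof}
Put $J_\la(x)=\#\{y\in E:|x-y|^2=\la\}$. It suffices to bound the size of the set $F=\{\max_{\la\in\La'}J_\la\ge J\}$, where $1\le J\le N^{n-2}$ and $t=JN^{2-n}$. We may assume that $N$ is large and that $E$ lies in a cube of side $N$. Then $\#F\lesssim N^n$, so we may also assume that
\begin{equation}\label{small}
\#E\le N^{n-\eps}t^p=N^{2-\kappa-\eps}J^{1+\gamma}.
\end{equation}

\emph{Case 1: $J^{1-\gamma}\ge N^{2-\kappa}$.} Let $Q=\min(t^{-\gamma},N/4)$. Fix a smooth function $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$, and define on the circle
\[
\chi_Q(\theta)=\sum_{q\le Q}\sum_{a\in\U_q}\chi\big(qN^2(\theta-a/q)/Q\big).
\]
The terms have disjoint supports. For $y\in[-N,N]^n$ and $l=|y|^2-\la$, we split the integral $\one_{l=0}=\int_0^1e(\theta l)\,d\theta$ by means of $\chi_Q$ and $1-\chi_Q$. The first part is
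\[
\sum_{q\le Q}c_q(l)\,\frac Q{qN^2}\,\widehat\chi\Big(-\frac{Ql}{qN^2}\Big).
\]
When $l=0$, this is at most $4Q^2/N^2\le1/4$. When $l\ne0$, it is $O(QN^{\eps/2-2})$, because $|c_q(l)|\le(q,l)$. By \eqref{small}, the first part contributes at most $J_\la(x)/4+O(N^{-\eps/2}J)$ to $J_\la(x)$. So at each point of $F$, the second part contributes at least $J/2$ for some $\la$.

By Minkowski's inequality and Plancherel's theorem, as in \cite[Lemma 7]{ACHK}, the maximal function of the second part has $\ell^2$ operator norm at most
\begin{equation}\label{minor}
\int_0^1(1-\chi_Q(\theta))\sup_\xi\Big|\sum_{|z|\le N}e(\theta z^2+\xi z)\Big|^nd\theta .
\end{equation}
Write $\theta=a/q+\zeta$ with $(a,q)=1$, $q\le N$ and $|\zeta|\le1/(qN)$, and put $w=q+qN^2|\zeta|$. By Weyl's inequality \cite[Chapter 2]{Vau}, the inner sum is $O(N^{1+\eps}w^{-1/2})$. We have $w\ge Q$ wherever $\chi_Q\ne1$, and the set where $w\le Y$ has measure $O(Y^2/N^2)$. Hence \eqref{minor} is $O(N^{n-2+\eps}Q^{2-n/2})$, and
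\[
\#F\lesssim N^{2\eps}t^{-2}Q^{4-n}\,\#E .
\]
It remains to check that $Q^{n-4}\gtrsim t^{\gamma-1}$. If $Q=t^{-\gamma}$, this holds because $(n-4)\gamma\ge1$. If $Q=N/4$, it is the hypothesis of Case 1.

\emph{Case 2: $J^{1-\gamma}<N^{2-\kappa}$.} Since $\kappa\ge1+2\gamma$, we have $J\le N$, and \eqref{small} gives $\#E\le NJ^{1-\gamma}$. For distinct $y,y'\in E$, there are $O(N^{n-3+\eps})$ points $x$ with $|x-y|^2=|x-y'|^2=\la$. To see this, fix all coordinates of $x$ except three, one of which is a coordinate where $y$ and $y'$ differ. The remaining three lie on a circle whose equations have coefficients $O(N^2)$, and such a circle has $O(N^\eps)$ lattice points by the divisor bound for definite binary forms. Therefore
\[
J^2\,\#F\le\sum_{\la\in\La'}\sum_xJ_\la(x)^2\lesssim N^\kappa\big(N^{n-2}\#E+N^{n-3+\eps}(\#E)^2\big)\lesssim N^{(n-2)p+\eps}J^{1-\gamma}\,\#E ,
\]
which is the required bound.
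\end{proof}

\begin{proof}[Proof of the upper bounds for $B_\La$ in Theorem \ref{main}]
By interpolation with the trivial bound on $\ell^\infty$, it suffices to prove that
\begin{equation}\label{rwt}
\#\{B_\La\one_E>t\}\lesssim t^{-p-\eps}\,\#E\qquad(0<t<1)
\end{equation}
for every $\eps>0$ and for $p$ slightly above the claimed threshold.

(i) For sparse $\La$ we have $P(\La)\le(n-1)/(n-2)<4/3$, so we may assume that $p'\ge4$. Let $L=\lcm(1,\dots,W)$. Since $\log L\lesssim W$, there is a constant $A$ such that at most $W^A$ members of $\La$ are below $L^{32}$. Parts (b) and (c) of Proposition \ref{large} then cover all $\la\ge W^{32C_1}$. Only $O((\log W)^C)$ members of $\La$ remain, and each $B_\la$ is a contraction on $\ell^p$. This proves \eqref{rwt}.

(ii) We show that $\alpha<1/(n-1)$ forces $\La$ to be sparse. In this case $\nu(\varpi)\lesssim\varpi^b$ for some $b<1$. Gallagher's larger sieve \cite{Gal} gives
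\[
\#(\La\cap[1,X])\le\Big(\sum_{\varpi\le z}\log\varpi\Big)\Big/\Big(\sum_{\varpi\le z}\frac{\log\varpi}{\nu(\varpi)}-\log X\Big)
\]
whenever the denominator is positive. Take $z=(C\log X)^{1/(1-b)}$ with $C$ large.

(iii) By \cite{MSW} we may assume that $p\le n/(n-2)$. Since $p'<n-3$, Proposition \ref{large}(a) covers all $\la\ge W^{32C_1}$. The smaller members of $\La$ lie in $O(\log W)$ intervals $[N^2/4,N^2]$ with $N\lesssim W^{16C_1}$. Lemma \ref{scale} applies to each of them, because $\gamma>2\delta/(n-2)$. We use it with $\eps/(32C_1)$ in place of $\eps$ and obtain \eqref{rwt}.
\end{proof}

\section{Comparison of prime points with integer points}\label{sec6}

In this section we prove Theorem \ref{comparison}. It suffices to prove \eqref{rwt} for $A_\La$. Let $R=C_0t^{-3}$, and let $C_2$ be large in terms of $\eps$. For $\la\le R^{C_2}$ we have $A_\la\one_E\lesssim(\log R)^nB_\la\one_E$, which is acceptable. So let $\la>R^{C_2}$, and let $X$ be the power of $2$ with $X\le\la<2X$. Since $\one_E\le1$, any part of the kernel of mass $O(1/R)$ may be discarded. Since $n-1\ge5$, we have
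\begin{equation}\label{slice}
\sum_{y:\,y_i=b}\sigma_\la(y)\lesssim\la^{-1/2}\qquad(b\in\Z).
\end{equation}

We majorize the primes by Selberg's sieve, in the Fourier form used in \cite{GT}. Put $z=X^{1/(800n^2)}$ and $G=\sum_{r\le z}\mu^2(r)/\varphi(r)\ge\log z$, and let
\[
\vartheta(b)=\frac1G\Big(\sum_{r\le z}\frac{\mu(r)}{\varphi(r)}c_r(b)\Big)^2=\sum_{r\le z^2}w_X(r)c_r(b).
\]
Then $\vartheta\ge0$, and $\vartheta(\varpi)=G$ for primes $\varpi>z$. The expansion on the right runs over squarefree $r$ and comes from the identity $c_\varpi^2=(\varpi-1)+(\varpi-2)c_\varpi$. For each factorization $r=r_1r_2r_3$ and each $h\le z$, the pair of moduli $r_1r_3h$, $r_2r_3h$ contributes at most $\mu^2(h)/(G\varphi(r)\varphi(h))$ to $|w_X(r)|$. Thus
\begin{equation}\label{w}
|w_X(r)|\le3^{\omega(r)}/\varphi(r).
\end{equation}
By \eqref{slice}, the prime points with a coordinate at most $z$ may be discarded. The rest of the kernel of $A_\la$ is at most a constant times
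\[
\sigma_\la(y)\prod_{i=1}^n\vartheta(y_i)=\sigma_\la(y)\sum_{\bfr}w_X(\bfr)c_{\bfr}(y),
\]
where $w_X(\bfr)=\prod_iw_X(r_i)$ and $c_{\bfr}(y)=\prod_ic_{r_i}(y_i)$.

\subsection{Small moduli}
Let $\tau_R(b)$ be the number of divisors $d\le R$ of $b$. For squarefree $r$ we have $|c_r(b)|=\varphi((r,b))$. So the terms with $\max_ir_i\le R$ contribute $O(R^\eps\sigma_\la(y)\prod_i\tau_R(y_i))$. Where all $\tau_R(y_i)\le R^\eps$, this is $O(R^{(n+1)\eps}\sigma_\la(y))$, which is acceptable by the hypothesis on $B_\La$. By \eqref{slice}, for any fixed $k>n$ the remaining part has mass at most a constant times
\[
R^{\eps-(k-n)\eps}\la^{-1/2}\sum_{|b|\le\sqrt\la}\tau_R(b)^k\lesssim R^{2\eps-(k-n)\eps},
\]
provided that $C_2\ge2k$. For large $k$ this part may be discarded.

\subsection{Large moduli}
We show that the terms with $\max_ir_i>R$ have a maximal function of $\ell^2$ operator norm $O(R^{-1/3})$. By Chebyshev's inequality, this completes the proof.

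Apply Lemma \ref{approx} with $W=z^{8n}$ and $\mathcal Q=\{q\le W\}$. Modulating the kernels does not change the norm of a maximal operator, and by \eqref{w} the Fourier coefficients of our weight have total size $O(z^{4n})$. So replacing $\sigma_\la$ by $K_\la\Psi_\la$ costs $O(z^{-4n})$ for each $X$. The sum over $X$ is $O(1/R)$ when $C_2$ is large.

It remains to treat the kernels $\psi_{\bfr}\Psi_\la$, where $\psi_{\bfr}(y)=e(a|y|^2/q)c_{\bfr}(y)$ and $a\in\U_q$. Write $r_i=d_ir_i'$ with $d_i=(r_i,q)$. Fix $a/q$, the $d_i$, and a power of two $Y$, and consider the $\bfr$ with $Y\le\max_ir_i'<2Y$. Necessarily $Y\ge R/(2q)$. The function $\psi_{\bfr}$ has a period $M\le q(2Y)^n$. Its Fourier coefficients are $O(q^{-n/2}\prod_i\varphi(d_i))$, and they are supported on the cosets
\[
(b_1/r_1',\dots,b_n/r_n')+q^{-1}\Z^n,\qquad b_i\in\U_{r_i'} .
\]
These cosets are distinct as $\bfr$ and the $b_i$ vary, and their points are $(2Yq)^{-2}$-separated. Put $s_0=10(2Yq)^n$. Whenever such a term occurs for a given $\la$, we have $q,Y\le W$, and so $\la^{1/8}\ge s_0$.

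Let $f_{\bfr}$ be the Fourier restriction of $f$ to the $1/s_0$-neighborhood of the spectrum of $\psi_{\bfr}$. Then $\sum_{\bfr}\|f_{\bfr}\|_2^2\le\|f\|_2^2$. Let $g_{\bfr}$ be obtained from $f_{\bfr}$ by multiplying its Fourier transform, near each point of the spectrum, by the corresponding coefficient of $\psi_{\bfr}$. Comparing multipliers, we find that
\[
(\psi_{\bfr}\Psi_\la)*f=(M^n\one_{M\Z^n}\Psi_\la)*g_{\bfr}.
\]
On each class modulo $M$, the supremum over $\la$ of the right side is controlled by \eqref{Sstar} with $H=M$, $p=2$ and $\La=\N$. Its norm is therefore $O(q^{-n/2}\prod_i\varphi(d_i)\|f_{\bfr}\|_2)$. We multiply by the bound \eqref{w}, use the Cauchy--Schwarz inequality in $\bfr$, and sum over the $d_i$. The result is $O(q^{1/3-n/2}Y^{-1/3}\|f\|_2)$. Summing over $Y$, $a$ and $q$ gives
\[
\sum_{q\ge1}q^{4/3-n/2}(q/R)^{1/3}\|f\|_2\lesssim R^{-1/3}\|f\|_2 ,
\]
since $n\ge6$. This proves Theorem \ref{comparison}, and with it the upper bounds for $A_\La$ in Theorem \ref{main}. \qed

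\section{Necessary conditions}\label{sec7}

The lower bounds in Theorem \ref{main} use no equidistribution. For both $A_\La$ and $B_\La$ they follow from the next result, the case $p=1$ being covered by interpolation. The first two tests are familiar from \cite{MSW,SWW,H26}. The third develops the periodic tests of Zienkiewicz and of \cite{CH}.

\begin{prop}
For each $\la\in\La$, let $\mu_\la$ be a probability measure on $\{y\in\Z^n:|y|^2=\la\}$. If $f\mapsto\sup_{\la\in\La}|\mu_\la*f|$ is bounded on $\ell^p(\Z^n)$, where $1<p\le2$, then $p\ge P(\La)$.
\end{prop}

\begin{proof}
\emph{Growth.} Test on a point mass. The measures $\mu_\la$ have disjoint supports of size $O(\la^{n/2-1})$, so H\"older's inequality gives $\sum_{\la\in\La}\la^{-(n-2)\gamma/2}<\infty$. Hence $\#(\La\cap[1,X])\lesssim X^{(n-2)\gamma/2}$, and $2\delta/(n-2)\le\gamma$.

\emph{Minkowski dimension.} We claim that $\nu_\infty(N^2,h)\lesssim h^{(n-1)\gamma}$. For $h\ge N$, this follows from the growth bound. For $1\le h<N$, choose $\gtrsim\nu_\infty(N^2,h)$ members of $\La\cap[N^2,2N^2]$ whose square roots are $3N/h$-separated. Let $f$ be the indicator of the ball of radius $N/h$. The functions $\mu_\la*f$ have mass $\asymp(N/h)^n$ and are supported in disjoint annuli with $O(N^n/h)$ lattice points each. By H\"older's inequality,
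\[
\nu_\infty(N^2,h)\,(N/h)^{np}(N^n/h)^{-\gamma}\lesssim(N/h)^n,
\]
which is the claim. Thus $\beta/(n-1)\le\gamma$.

\emph{Residue classes.} Let $q_1,\dots,q_j$ be distinct prime powers in $[Q,2Q)$, where $Q\ge2$ is an integer, and let $L$ be their product. We first show that
\begin{equation}\label{block}
K:=\nu(L)^{1/j}Q^{-\eps}\lesssim(Q^{n-1}/j)^\gamma .
\end{equation}
Since $j\le Q$, we may assume that $K\ge1$. For each $i$, form a random set $E_i\subset\Z_{q_i}^n$ by including each point independently with probability $K^{-1}Q^{1-n}$. Let $f=\sum_i\one_{E_i}$. This is an $L$-periodic random function with a translation invariant law, and
\[
\E f(0)^p\le\E f(0)^2\le2jK^{-1}Q^{1-n}.
\]
By truncation, the maximal inequality holds for periodic functions with normalized norms. Hence
\begin{equation}\label{upper}
\E\sup_{\la\in\La}\mu_\la*f(0)\lesssim(jK^{-1}Q^{1-n})^{1/p}.
\end{equation}

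Call a class $a\bmod q_i$ \emph{marked} if $E_i$ meets $\Sigma_{a,q_i}$. The marks are independent, and by \eqref{count} each has probability $\gtrsim1/K$. Let $J$ be the largest number of indices $i$ for which a single $\la\in\La$ is marked modulo $q_i$. Condition on the marks. If $a\bmod q_i$ is marked, then by symmetry each point of $\Sigma_{a,q_i}$ lies in $E_i$ with conditional probability $\gtrsim Q^{1-n}$. So the left side of \eqref{upper} is $\gtrsim Q^{1-n}\E J$.

To bound $\E J$ from below, let $\La_0$ be the image of $\La$ modulo $L$. We obtain $\La_i$ by intersecting $\La_{i-1}$ with one class modulo $q_i$. If some class contains a proportion at least $1/K$ of $\La_{i-1}$, we choose it. Otherwise we call the step \emph{branching}. In a branching step, the classes that contain a proportion at least $1/(4Q)$ cover half of $\La_{i-1}$, so there are at least $K/2$ of them. We choose one of these, a marked one if possible. Given the previous steps, it is marked with probability $\gtrsim1$.

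The set $\La_j$ has one element. So the number $b$ of branching steps satisfies $\nu(L)\le K^j(4Q)^b$, which gives $b\ge\eps j/3$. Therefore $\E J\gtrsim j$, and \eqref{upper} becomes \eqref{block}.

Finally, let $q$ be arbitrary, and suppose that $j_i$ of the prime powers exactly dividing $q$ lie in $[2^i,2^{i+1})$. Since $\nu$ is submultiplicative on coprime moduli, \eqref{block} gives
\[
\nu(q)\le C^{\omega(q)}q^\eps\Big(q^{n-1}\Big/\prod_ij_i!\Big)^\gamma .
\]
The multinomial theorem with the weights $1/(2i^2)$, whose sum is less than $1$, shows that
\[
\omega(q)!\Big/\prod_ij_i!\le\prod_i(2i^2)^{j_i}\lesssim q^\eps .
\]
Hence $\nu(q)\lesssim q^{3\eps}(q^{n-1}/\omega(q)!)^\gamma$ for every $\eps>0$, and so $\alpha\le\gamma$.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{Applications}\label{sec8}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
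By Theorem \ref{main}, boundedness for all $p>1$ is equivalent to $P(\La)=1$. The condition $\alpha=0$ says that $\nu(q)\lesssim_\eps q^\eps$. By the larger sieve argument in Section \ref{sec5}, it implies that $\delta=0$. This proves Corollary \ref{cor1}. In Corollary \ref{cor2}, the last term of the maximum in \eqref{P} is at least $1/(n-4)$. It is therefore the largest of the three, and part (iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
For $n\ge7$ and $f\in L^2(\Omega)$, Theorem 4 of \cite{ACHK} states that $\mathcal A_\la f\to\int f\,d\mu$ almost everywhere as $\la\to\infty$ in $\Gamma$. By Theorem \ref{main} and Calder\'on's transference principle, $\sup_{\la\in\La}|\mathcal A_\la\,\cdot\,|$ is bounded on $L^p(\Omega)$ in the stated range. Convergence for all $f\in L^p(\Omega)$ follows by density.

Conversely, suppose that $p<P(\La)$ and that $\sup_{\la\in\La}|\mathcal A_\la f|$ is finite almost everywhere for every $f\in L^p(\Omega)$. The operators $\mathcal A_\la$ are positive and commute with an ergodic group of transformations. By Sawyer's theorem \cite{Saw}, their maximal function is of weak type $(p,p)$. Since the action is free, the Rokhlin lemma for $\Z^n$ \cite{Con} transfers this bound to $A_\La$ on $\Z^n$. By interpolation, $A_\La$ is then bounded on $\ell^{p_1}(\Z^n)$ for some $p_1<P(\La)$, contrary to Theorem \ref{main}.
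\end{proof}

The same argument, with Magyar's ergodic theorem \cite{Mag} in place of \cite[Theorem 4]{ACHK}, proves Theorem \ref{ergodic} for the averages over integer points when $n\ge6$.

\end{document}
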